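\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qn}[thm]{Question}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\FA}{\mathrm{A}}
\newcommand{\AR}{\mathrm{A}_{\mathbb R}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\LC}{\mathrm{LC}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\D}{\mathbb D}
\newcommand{\II}{\mathbb I}
\newcommand{\Nat}{\mathbb N}
\newcommand{\Real}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
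\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ptp}{\mathbin{\widehat\otimes}}
\newcommand{\wtp}{\mathbin{\overline\otimes}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\veps}{\varepsilon}

\title{\sc Failure of spectral synthesis for a product of two sets of synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the circle, and indeed every non-discrete locally compact group, contains a compact set of spectral synthesis $E$ such that $E\times E$ is not a set of synthesis, nor even of weak synthesis. This settles the product problem for sets of synthesis.

The main step is to show that every separable Banach space is complemented in the restriction algebra of some set of synthesis. The construction starts from the fact that the Fourier coefficients of the anti-diagonal of a compact group are scaled flip maps. As further applications, we characterize the sets of synthesis in abelian groups that always give products of synthesis, and we show that the tensor product formula fails for CSL algebras. In particular there are masa-bimodules without property~$S_\sigma$, which answers a question of Kraus.

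\medskip\noindent
MSC 2020: 43A45 (primary); 46B28, 46J10, 47L35 (secondary)
\end{abstract}

\section{Introduction}

\subsection{Background context}
Let $G$ be a locally compact group with Fourier algebra $\FA(G)$, and let $E\subseteq G$ be closed. There is a largest closed ideal with hull $E$, namely the ideal $I(E)$ of functions vanishing on $E$. There is also a smallest one, $J(E)$, which is the closure of the functions with compact support disjoint from $E$. One calls $E$ a \emph{set of synthesis} if $I(E)=J(E)$, and a \emph{set of weak synthesis} if the algebra $I(E)/J(E)$ is nilpotent (cf.\ \cite{War}). The quotient $\FA(E)=\FA(G)/I(E)$ is the \emph{restriction algebra} of $E$.

By the work of Schwartz and Malliavin, every non-discrete locally compact abelian (LCA) group contains closed sets which fail synthesis \cite[Chapter 7]{Rud}. No usable description of the sets of synthesis is known, so one would at least like to know which operations preserve them. This paper concerns the following question; see the introduction of \cite{ET}.

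\paragraph{The product problem.}
If $E_1\subseteq G_1$ and $E_2\subseteq G_2$ are sets of synthesis, must $E_1\times E_2$ be a set of synthesis in $G_1\times G_2$?

\medskip
For abelian groups, this asks whether the projective tensor product $\FA(E_1)\ptp\FA(E_2)$ is semisimple. By a theorem of Tomiyama \cite{Tom}, the answer is positive if one factor has the approximation property (AP). This covers, for instance, Helson sets of synthesis and closed subgroups. A counterexample must therefore meet two competing demands. Its restriction algebra must fail the AP, as Enflo's space does \cite{Enf}. It must also satisfy synthesis, which is itself a statement about approximation and is often proved by exhibiting finite-rank operators that converge to the identity.

There is a parallel problem for reflexive operator algebras. Gilfeather, Hopenwasser and Larson \cite{GHL} raised the question of when two subspace lattices satisfy the \emph{tensor product formula}
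\begin{equation}\label{eq:TPF}
\Alg\cL_1\wtp\Alg\cL_2=\Alg(\cL_1\otimes\cL_2).
\end{equation}
For projection lattices of von Neumann algebras this is Tomita's commutation theorem. Kraus \cite{Kr83} introduced a slice map condition, property $S_\sigma$, which implies \eqref{eq:TPF}, and he later showed that \eqref{eq:TPF} can fail for general lattices \cite{Kr91}. The case of commutative subspace lattices (CSLs) was left open. There the formula is known, for example, when one lattice has finite width \cite{HK}. Eleftherakis and Todorov \cite{ET} proved that weak$^*$-closed spans of finitely many masa-bimodules of finite width have $S_\sigma$. They record as open Kraus's question of whether every weak$^*$-closed masa-bimodule has it.

\subsection{The role of the anti-diagonal}
Let $G$ be compact, and let $\mu^{\rm ad}$ be the image of normalized Haar measure under $x\mapsto(x,x^{-1})$. Choi's computation of the anti-diagonal constant rests on the following formula \cite[Proposition 3.3]{Choi}: for $\pi,\sigma\in\widehat G$,
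\begin{equation}\label{eq:flip}
(\pi\otimes\sigma)(\mu^{\rm ad})=\begin{cases}0&\text{if }\pi\not\sim\sigma,\\ d_\pi^{-1}\mathsf X_\pi&\text{if }\pi=\sigma,\end{cases}
\end{equation}
where $d_\pi$ is the degree of $\pi$ and $\mathsf X_\pi$ is the flip map on $H_\pi\otimes H_\pi$.

In \cite{Choi} one takes trace norms in \eqref{eq:flip}. We take operator norms instead. For $G=\mathrm{SU}(2)$, each factor $d_\pi^{-1}$ then pays for one derivative along a one-parameter subgroup. Convolving $r$ anti-diagonals gives probability measures which are carried by the level sets of a single function, and whose Fourier coefficients are bounded in $C^r$ as functions of the level.

Smoothness of this kind is the traditional means of \emph{disproving} synthesis. It underlies the examples of Schwartz and Malliavin; for the anti-diagonal it goes back to Johnson \cite{Joh}, see also \cite{PS}. Our observation is that it can be reproduced on finite groups with uniform constants. Inside a product of such finite groups we can then prescribe a complemented subalgebra of a restriction algebra while \emph{retaining} synthesis.

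\subsection{Main results of this paper}
Our first result answers the product problem, already for $G_1=G_2=\T$.

\begin{thm}[Products can fail synthesis]\label{t:product}
Let $G_1$ and $G_2$ be non-discrete locally compact groups. There are compact sets of synthesis $E_i\subseteq G_i$ such that $E_1\times E_2$ is not a set of weak synthesis, and in particular not a set of synthesis. If $G_1=G_2$ we can take $E_1=E_2$.
\end{thm}

The underlying reason is that synthesis does not restrict which separable spaces can be complemented in $\FA(E)$.

\begin{thm}[Universality]\label{t:universal}
Let $X$ be a separable complex Banach space and $G$ a non-discrete locally compact group. There is a compact set of synthesis $E\subseteq G$ such that $X$ is isomorphic to a complemented subspace of $\FA(E)$.
\end{thm}

\begin{rem}
Complementation theorems of this type, and their use to produce spaces without the AP, are due to Milne \cite{Mil} for uniform algebras, and to Godefroy--Kalton \cite{GK} and Godefroy--Ozawa \cite{GO} for Lipschitz-free spaces. Those results served as models for Theorem~\ref{t:universal}.
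\end{rem}

It follows that the classical sufficient condition is also necessary.

\begin{thm}[Sets which always give products of synthesis]\label{t:AP}
Let $G_1$ and $G_2$ be LCA groups with $G_1$ non-discrete, and let $E_2\subseteq G_2$ be a set of synthesis. Then $E_1\times E_2$ is a set of synthesis for every set of synthesis $E_1\subseteq G_1$ if and only if $\FA(E_2)$ has the AP.
\end{thm}

Our last result answers the two operator-algebraic questions.

\begin{thm}[The tensor product formula fails for CSLs]\label{t:CSL}
There is a weak$^*$-closed masa-bimodule on a separable Hilbert space which does not have property $S_\sigma$. There is a CSL $\cL$ on a separable Hilbert space such that $\Alg\cL\wtp\Alg\cL\neq\Alg(\cL\otimes\cL)$.
\end{thm}

Section~\ref{s:prelim} collects known material. Section~\ref{s:flip} extracts what we need from \eqref{eq:flip}, and Section~\ref{s:construct} contains the main construction. Theorems \ref{t:product}, \ref{t:universal} and \ref{t:AP} are proved in Section~\ref{s:products}, and Theorem~\ref{t:CSL} in Section~\ref{s:CSL}. We close with some questions. An appendix proves the form of Varopoulos's transfer principle that we use.

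\section{Preliminaries}\label{s:prelim}

\subsection{Tensor products and the approximation property}
For Banach spaces $X$ and $Y$, let $\cN(X,Y)$ be the set of elements of $X\ptp Y$ annihilated by $\varphi\otimes\psi$ for all $\varphi\in X^*$ and $\psi\in Y^*$. We use two published results, valid for real and complex scalars.
\begin{itemize}
\item (Grothendieck; see \cite[Proposition 4.6]{Ryan}.) $Y$ has the AP if and only if $\cN(X,Y)=0$ for every Banach space $X$.
\item (Enflo \cite{Enf}.) Some separable Banach space fails the AP.
\end{itemize}
In the first statement it is enough to consider separable $X$. Indeed, if $\sum x_i\otimes y_i$ is a non-zero element of $\cN(X,Y)$, then by the Hahn--Banach theorem we may replace $X$ by the closed span of the $x_i$.

\begin{lem}\label{l:slice}
Let $Y_1,\dots,Y_n$ be Banach spaces of functions, with continuous point evaluations. Then $w\in Y_1\ptp\cdots\ptp Y_n$ vanishes as a function of $n$ variables if and only if it is annihilated by $\varphi_1\otimes\dots\otimes\varphi_n$ for all $\varphi_l\in Y_l^*$.
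\end{lem}

\begin{proof}
Applying functionals to $w$ in all places but the $l$th gives an element of $Y_l$, which is zero if every point evaluation annihilates it. So point evaluations can be replaced by arbitrary functionals, one place at a time. The converse is clear.
\end{proof}

In particular $\cN(\FA(E_1),\FA(E_2))$ is an ideal of $\FA(E_1)\ptp\FA(E_2)$. The next lemma is well known.

\begin{lem}\label{l:radical}
If $E_1$ and $E_2$ are sets of synthesis in LCA groups $G_1$ and $G_2$, then the algebras $I(E_1\times E_2)/J(E_1\times E_2)$ and $\cN(\FA(E_1),\FA(E_2))$ are isomorphic.
\end{lem}

\begin{proof}
We have $\FA(G_1\times G_2)=\FA(G_1)\ptp\FA(G_2)$. The kernel of the quotient map onto $\FA(E_1)\ptp\FA(E_2)$ is the closure of
\[ I(E_1)\otimes\FA(G_2)+\FA(G_1)\otimes I(E_2)=J(E_1)\otimes\FA(G_2)+\FA(G_1)\otimes J(E_2). \]
This is a closed ideal with hull $E_1\times E_2$. It lies in $J(E_1\times E_2)$, since compactly supported functions are dense in each $\FA(G_i)$. By minimality it equals $J(E_1\times E_2)$. Now apply Lemma~\ref{l:slice}.
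\end{proof}

\subsection{Boolean groups}
By a \emph{Boolean group} we mean a product of finitely or countably many copies of $\{\pm1\}$. We write $\D=\{\pm1\}^{\Nat}$. If $K$ is Boolean, then $\FA(K)$ consists of the sums $u=\sum_{\chi\in\widehat K}c_\chi\chi$ with $\norm u=\sum|c_\chi|<\infty$. A finite sum of this form is a \emph{polynomial}. The polynomials are exactly the locally constant functions, and so \emph{a polynomial which vanishes on a closed set $E$ belongs to $J(E)$}. Such polynomials are dense in $J(E)$. The indicator function of a coset of an open subgroup has norm~$1$.

We write $\AR(K)$ and $\AR(E)$ for the real algebras of real-valued functions in $\FA(K)$ and $\FA(E)$. Since characters are real-valued, $\FA(K)$ and $\FA(E)$ are their complexifications. For a measure $\lambda$ on $K$, put $\widehat\lambda(\chi)=\int\chi\,d\lambda$.

\subsection{Passing to other groups}
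We carry out our construction in $\D$. The following known results then move it to other groups. The ideals $I(E)$ and $J(E)$ make sense in any regular Banach function algebra, and we indicate the algebra by a subscript when necessary.

\begin{lem}\label{l:quotient}
Let $S$ be a set of synthesis in a locally compact group $G$, and let $E\subseteq S$ be closed. Then $I_{\FA(G)}(E)/J_{\FA(G)}(E)\cong I_{\FA(S)}(E)/J_{\FA(S)}(E)$ as algebras.
\end{lem}

\begin{proof}
The restriction map $q:\FA(G)\to\FA(S)$ has kernel $J_{\FA(G)}(S)\subseteq J_{\FA(G)}(E)$, so $q(J_{\FA(G)}(E))$ is closed. By regularity, an element of $\FA(S)$ with compact support disjoint from $E$ has an extension with the same property. Hence $J_{\FA(G)}(E)=q^{-1}(J_{\FA(S)}(E))$. The corresponding identity for $I$ is clear.
\end{proof}

If $H$ is a closed subgroup of $G$, then $H$ is a set of synthesis \cite{TT}, and its restriction algebra is its own Fourier algebra \cite{Herz}. So for $E\subseteq H$, the algebras $\FA(E)$ and $I(E)/J(E)$ are the same whether computed in $H$ or in $G$.

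Moreover, every non-discrete locally compact group has a non-discrete closed abelian subgroup (this reduction is used in \cite{KL}). If the identity component is non-trivial, take the closure of a non-trivial one-parameter subgroup. Otherwise there is an infinite compact open subgroup, and this contains an infinite abelian subgroup by Zelmanov's theorem \cite{Zel}; take its closure.

\begin{prop}[Varopoulos]\label{p:transfer}
Let $E\subseteq\D$ be a set of synthesis and $G$ a non-discrete LCA group. There are a compact set of synthesis $E'\subseteq G$ and a continuous map $E'\to E$, composition with which defines a bounded homomorphism $\FA(E)\to\FA(E')$ that has a bounded linear left inverse.
\end{prop}

This belongs to the theory of \cite{Var}. A proof is given in Appendix~\ref{app}.

\section{Smooth families of measures from the anti-diagonal}\label{s:flip}

Fix $r\in\Nat$ and put $\II=[-1/2,1/2]$. For a $C^r$ function $\psi$ on an interval, write $\norm\psi_{C^r}=\max_{0\le k\le r}\norm{\psi^{(k)}}_\infty$. The goal of this section is Proposition~\ref{p:finite}, which is all that will be used later.

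Let $H=\mathrm{SU}(2)^{r+1}$, with coordinates $x_0,\dots,x_r$, and let $g_\theta=\operatorname{diag}(e^{i\theta},e^{-i\theta})$. Let $\mu_\theta$ be the image of normalized Haar measure on $\mathrm{SU}(2)^r$ under
\[ (z_1,\dots,z_r)\mapsto(z_1,\,z_1^{-1}z_2,\,\dots,\,z_{r-1}^{-1}z_r,\,z_r^{-1}g_\theta). \]
This is a probability measure on $H$, carried by the set where $x_0x_1\cdots x_r=g_\theta$.

\begin{lem}\label{l:flip}
For each $w\in\FA(H)$, the function $\theta\mapsto\int w\,d\mu_\theta$ is of class $C^r$ on $\Real$, with $C^r$-norm at most $\norm w_{\FA(H)}$.
\end{lem}

\begin{proof}
We have $\mu_\theta=\mu^{(1)}*\dots*\mu^{(r)}*\delta_{(e,\dots,e,g_\theta)}$, where $\mu^{(l)}$ is a copy of $\mu^{\rm ad}$ placed in coordinates $l-1$ and $l$. Let $\rho=\pi_0\otimes\dots\otimes\pi_r\in\widehat H$. By \eqref{eq:flip}, $\rho(\mu_\theta)=0$ unless all the $\pi_l$ equal one representation $\pi$, and in that case
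\[ \rho(\mu_\theta)=d_\pi^{-r}\,U\,(I\otimes\dots\otimes I\otimes\pi(g_\theta)), \]
where $U$ is a product of $r$ flip maps, hence unitary. Now $\pi(g_\theta)=\exp(i\theta\Delta)$ for a Hermitian matrix $\Delta$ with eigenvalues $d_\pi-1,d_\pi-3,\dots,1-d_\pi$. So for $k\le r$ the $k$th derivative of $\theta\mapsto\rho(\mu_\theta)$ has operator norm at most $d_\pi^{k-r}\le1$.

Write $w=\sum_\rho\Tr(W_\rho\,\rho(\cdot))$, where the trace norms of the $W_\rho$ sum to $\norm w_{\FA(H)}$. The series $\int w\,d\mu_\theta=\sum_\rho\Tr(W_\rho\,\rho(\mu_\theta))$ can then be differentiated term by term $r$ times, with the stated bound.
\end{proof}

Next we pass to a Boolean group by separating variables, in the spirit of \cite{Var}.

\begin{prop}\label{p:continuous}
There are a Boolean group $K_0$, a function $f\in\AR(K_0)$, a constant $M_0\ge1$ and probability measures $(\nu_s)_{s\in\II}$ on $K_0$ such that:
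\begin{enumerate}
\item $f=s$ almost everywhere with respect to $\nu_s$;
\item for each character $\chi$, the function $s\mapsto\widehat{\nu_s}(\chi)$ lies in $C^r(\II)$ and has norm at most $M_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $\Phi:H\to\Real$ by $\Phi(x)=\operatorname{Im}\,(x_0\cdots x_r)_{11}$, so that $\Phi=\sin\theta$ on $\supp\mu_\theta$. The function $\Phi(x^{-1}y)$ is a real linear combination of monomials in the real and imaginary parts of the matrix entries of $x$ and $y$. Thus
\[ \Phi(x^{-1}y)=\sum_{i=1}^m c_i\,\alpha_i(x)\beta_i(y)\qquad(x,y\in H) \]
with $c_i\in\Real$ and continuous $\alpha_i,\beta_i:H\to[-1,1]$.

The function $\ell(\omega)=\sum_n2^{-n}\omega_n$ belongs to $\AR(\D)$, and binary expansion gives a Borel map $\gamma:[-1,1]\to\D$ with $\ell\circ\gamma=\mathrm{id}$. Put $K_0=\D^m\times\D^m$, and define $f\in\AR(K_0)$ and $\Theta:H\times H\to K_0$ by
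\[ f\bigl((\omega^i)_i,(\tilde\omega^i)_i\bigr)=\sum_{i=1}^m c_i\,\ell(\omega^i)\ell(\tilde\omega^i),\qquad
\Theta(x,y)=\bigl((\gamma(\alpha_i(x)))_i,(\gamma(\beta_i(y)))_i\bigr). \]
Then $f(\Theta(x,xz))=\Phi(z)$. Let $\nu_s$ be the distribution of $\Theta(x,xz)$, where $x$ is Haar distributed on $H$, and $z$ is independent of $x$ with distribution $\mu_{\arcsin s}$. This gives (i).

If $\chi$ is a character of $K_0$, then $\chi(\Theta(x,y))=\xi(x)\eta(y)$ for Borel functions $\xi,\eta:H\to\{\pm1\}$. The function $w(z)=\int_H\xi(x)\eta(xz)\,dx$ is a coefficient of the regular representation at two unit vectors, so $\norm w_{\FA(H)}\le1$. By Fubini's theorem $\widehat{\nu_s}(\chi)=\int w\,d\mu_{\arcsin s}$. Since $\arcsin$ is smooth on $\II$, part (ii) follows from Lemma~\ref{l:flip}.
\end{proof}

To replace $K_0$ by a finite group without losing the exact equality in (i), we need two elementary lemmas.

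\begin{lem}\label{l:range}
Let $T\subseteq[-\delta,\delta]$ be finite and non-empty. There are a finite Boolean group $L$ and $h\in\AR(L)$ such that $\norm h\le\delta$ and $T\subseteq h(L)$.
\end{lem}

\begin{proof}
List $T$ as $t_0<\dots<t_m$, and define $h(\omega)=\frac12(t_0+t_m)+\frac12\sum_{l=1}^m(t_l-t_{l-1})\omega_l$ on $\{\pm1\}^m$. Its norm is $\max(|t_0|,|t_m|)$. It takes the value $t_l$ when the first $l$ coordinates are $1$ and the others are $-1$.
\end{proof}

\begin{lem}[Dilution]\label{l:dilute}
Let $L$ be a finite Boolean group, let $h\in\AR(L)$, and let $N\ge2$ be a power of $2$. There are a non-trivial finite Boolean group $L^\sharp$, a function $h^\sharp\in\AR(L^\sharp)$ with $\norm{h^\sharp}\le N\norm h$, and a map $\lambda\mapsto\lambda^\sharp$ from probability measures on $L$ to probability measures on $L^\sharp$, such that:
\begin{enumerate}
\item if $h=s$ on $\supp\lambda$, then $h^\sharp=s$ on $\supp\lambda^\sharp$;
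\item for each character $\chi\ne1$ of $L^\sharp$ there are $c\in\{0,\pm1\}$ and $\chi'\in\widehat L$ such that $\widehat{\lambda^\sharp}(\chi)=cN^{-1}\widehat\lambda(\chi')$ for all $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be a Boolean group of order $N$. Put $L^\sharp=R\times L^R$ and $h^\sharp(i,(\omega_j)_j)=h(\omega_i)$. The indicator function of a point of $R$ has norm $1$, so $\norm{h^\sharp}\le N\norm h$. To sample from $\lambda^\sharp$, choose $i\in R$ uniformly; then, independently, choose $\omega_i$ according to $\lambda$ and each other $\omega_j$ uniformly. Part (i) is clear. For $\chi=(\chi_R,(\chi_j)_{j\in R})$ we have
\[ \widehat{\lambda^\sharp}(\chi)=\frac1N\sum_{i\in R}\chi_R(i)\,\widehat\lambda(\chi_i)\prod_{j\ne i}1_{\{\chi_j=1\}}. \]
This is zero if at least two of the $\chi_j$ are non-trivial, and also if all of them are trivial and $\chi_R\neq1$. If $\chi_i$ is the only non-trivial one, it equals $\chi_R(i)N^{-1}\widehat\lambda(\chi_i)$.
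\end{proof}

\begin{prop}[Finite models]\label{p:finite}
For each $r\in\Nat$ and $M\ge1$ there is a constant $C$ with the following property. For every finite non-empty $S\subseteq\II$ there are a non-trivial finite Boolean group $L$, a function $h\in\AR(L)$ with $\norm h\le C$, and probability measures $(\lambda_s)_{s\in S}$ on $L$, such that:
\begin{enumerate}
\item $h=s$ on $\supp\lambda_s$;
\item for each character $\chi\ne1$, the function $s\mapsto\widehat{\lambda_s}(\chi)$ extends from $S$ to a real function in $C^r(\II)$ of norm at most $1/M$.
\end{enumerate}
\end{prop}

The important point is that $C$ does not depend on $S$.

\begin{proof}
Take $K_0,f,M_0,\nu_s$ from Proposition~\ref{p:continuous}. Since $S$ is finite, there is a power $N\ge 2$ of $2$ such that every function $S\to[-1/N,1/N]$ has an extension to $\II$ of $C^r$-norm at most $1$. Choose a real polynomial $p$ on $K_0$ with $\norm{f-p}\le1/N$. Regard $p$ as a function on a finite quotient group $L_0$ of $K_0$, and let $\nu_s'$ be the image of $\nu_s$ on $L_0$. By Proposition~\ref{p:continuous}(i),
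\[ T=\{s-p(\omega):s\in S,\ \omega\in\supp\nu_s'\}\subseteq[-1/N,1/N]. \]

Apply Lemma~\ref{l:range} to $T$, and then apply Lemma~\ref{l:dilute}, with parameter $N$, to point masses. We obtain a finite Boolean group $L_1$, a function $h_1\in\AR(L_1)$ with $\norm{h_1}\le1$, and probability measures $(\kappa_t)_{t\in T}$ on $L_1$, such that $h_1=t$ on $\supp\kappa_t$ and $|\widehat{\kappa_t}(\chi_1)|\le1/N$ for all $\chi_1\ne1$.

On $L_0\times L_1$ put
\[ h'(\omega,\zeta)=p(\omega)+h_1(\zeta),\qquad
\lambda_s'=\sum_{\omega\in\supp\nu_s'}\nu_s'(\{\omega\})\,\delta_\omega\otimes\kappa_{s-p(\omega)}. \]
Then $\norm{h'}\le\norm f+2$ and $h'=s$ on $\supp\lambda_s'$. Consider the Fourier coefficient of $\lambda_s'$ at $(\chi_0,\chi_1)$. If $\chi_1=1$ it equals $\widehat{\nu_s}(\chi_0)$, and otherwise it has modulus at most $1/N$. In both cases it extends, as a function of $s$, with $C^r$-norm at most $M_0$.

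Finally, apply Lemma~\ref{l:dilute} to $h'$ and the $\lambda_s'$, with a fixed parameter $N_0\ge MM_0$. This proves the result with $C=N_0(\norm f+2)$.
\end{proof}

\section{Sets of synthesis with a prescribed complemented subalgebra}\label{s:construct}

In this section $\Omega$ is a non-empty, compact, metrizable, totally disconnected space, and $\LC(\Omega)$ denotes its algebra of locally constant real functions. The following terminology is only for convenience.

\begin{dfn}\label{d:smooth}
A \emph{smooth algebra} on $\Omega$ is a real Banach algebra $B$ of continuous real functions on $\Omega$, with $\norm1=1$ and $\norm\cdot_\infty\le\norm\cdot$, such that:
\begin{enumerate}
\item $\LC(\Omega)$ is a dense subspace of $B$;
\item for some $r\in\Nat$ and $M\ge1$, we have $\norm{\psi\circ F}\le M\norm\psi_{C^r}$ for all real $\psi\in C^r(\II)$ and all $F\in\LC(\Omega)$ with $\norm F\le1/2$.
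\end{enumerate}
\end{dfn}

\begin{thm}[The main construction]\label{t:construct}
Let $B$ be a smooth algebra on $\Omega$. There are a set of synthesis $E\subseteq\D$ and a continuous surjection $\tau:E\to\Omega$ such that $a(F)=F\circ\tau$ defines a bounded homomorphism $a:B\to\AR(E)$, which has a bounded linear left inverse $b$.
\end{thm}

\begin{proof}
\emph{Step 1: the set $E$.}
The space $\LC(\Omega)$ is the union of an increasing sequence of finite-dimensional subspaces. Choose a sequence $(y_k)$ in $\LC(\Omega)$, with $\norm{y_k}\le1/2$, which contains a dense subset of the ball of radius $1/2$ in each of these subspaces. In finite dimensions, the convex hull of a dense subset of a ball contains the interior of the ball. Hence
\begin{equation}\label{eq:convex}
\text{each $F\in\LC(\Omega)$ with $\norm F\le1/4$ is a finite convex combination of the $y_k$.}
\end{equation}
In particular, the $y_k$ separate the points of $\Omega$.

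Take $r$ and $M$ from Definition~\ref{d:smooth}, and let $C$ be the constant from Proposition~\ref{p:finite}. Applying that proposition to $S=y_k(\Omega)$ gives $L_k$, $h_k$ and measures $\lambda_{k,s}$. Put $K=\prod_kL_k$, which is isomorphic to $\D$. For $t\in\Omega$ let
\[ Z_k(t)=\supp\lambda_{k,y_k(t)},\qquad E_t=\prod_kZ_k(t),\qquad P_t=\bigotimes_k\lambda_{k,y_k(t)}, \]
so that $P_t$ is a probability measure carried by $E_t$. Let $E=\bigcup_{t\in\Omega}E_t$.

Each map $t\mapsto Z_k(t)$ is locally constant, so $\{(t,\zeta):\zeta\in E_t\}$ is closed in $\Omega\times K$. If $\zeta\in E_t$ then $h_k(\zeta_k)=y_k(t)$ for all $k$, so $\zeta$ determines $t$. Therefore $E$ is compact, and the surjection $\tau:E\to\Omega$ which sends $E_t$ to $t$ is continuous.

\medskip
\emph{Step 2: the maps $a$ and $b$.}
The polynomial $\zeta\mapsto h_k(\zeta_k)$ has norm at most $C$ and agrees on $E$ with $y_k\circ\tau$. By \eqref{eq:convex}, for each $F\in\LC(\Omega)$ there is a real polynomial $p_F$ on $K$ such that
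\begin{equation}\label{eq:lift}
p_F=F\circ\tau\ \text{ on }E,\qquad\norm{p_F}\le4C\norm F.
\end{equation}
By density, $a$ maps $B$ into $\AR(E)$ with norm at most $4C$.

For $u\in\AR(K)$ define $(b_0u)(t)=\int u\,dP_t$. If $\chi=(\chi_k)$ is a character of $K$, then $b_0\chi$ is the product, over the finitely many $k$ with $\chi_k\ne1$, of the functions $t\mapsto\widehat{\lambda_{k,y_k(t)}}(\chi_k)$. Each factor has the form $\psi\circ y_k$ with $\norm\psi_{C^r}\le1/M$, and so lies in the unit ball of $B$. Hence $b_0\chi$ lies in the unit ball of $B$, and $b_0$ is a contraction from $\AR(K)$ to $B$. Since each $P_t$ is carried by $E_t$, it induces a bounded map $b:\AR(E)\to B$ with $ba=\mathrm{id}$.

\medskip
\emph{Step 3: synthesis.}
Let $u\in I(E)$. We must show that $u\in J(E)$, and we may assume that $u$ is real. Given $\veps>0$, choose a real polynomial $g$ with $\norm{g-u}<\veps$. For some $n$, it is a function on $K_n=L_1\times\dots\times L_n$. Grouping the terms of the Fourier series, write
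\[ g-u=\sum_{\chi\in\widehat{K_n}}\chi\,v_\chi,\qquad\sum_\chi\norm{v_\chi}<\veps, \]
where each $v_\chi\in\AR(K)$ depends only on the coordinates $k>n$. Put $F_\chi=b_0v_\chi\in B$, so that $\sum_\chi\norm{F_\chi}<\veps$.

Partition $\Omega$ into finitely many non-empty clopen sets $W$, on each of which $y_1,\dots,y_n$ are constant. The set $Z(W)=\prod_{k\le n}Z_k(t)$ does not depend on the choice of $t\in W$. Fix $t\in W$ and $\zeta\in Z(W)$. Then $u$ vanishes on $\{\zeta\}\times\prod_{k>n}Z_k(t)$. Integrating $g-u$ over this set with respect to $\bigotimes_{k>n}\lambda_{k,y_k(t)}$ gives $g(\zeta)=\sum_\chi\chi(\zeta)F_\chi(t)$. Thus we have the identities
\begin{equation}\label{eq:relations}
\sum_{\chi\in\widehat{K_n}}\chi(\zeta)\,1_WF_\chi=g(\zeta)\,1_W\quad\text{in }B,\qquad\text{for all $W$ and all }\zeta\in Z(W).
\end{equation}

We now make the $F_\chi$ locally constant while preserving these linear relations. Let $V_W\subseteq B$ be the finite-dimensional space spanned by $1_W$ and the functions $1_WF_\chi$. Extend $1_W$ to a basis of $V_W$, and approximate the other basis vectors by locally constant functions. This gives a linear map $R_W:V_W\to\LC(\Omega)$ which fixes $1_W$ and is as close as we wish to the inclusion map. Put
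\[ \widetilde F_\chi=\sum_W1_W\,R_W(1_WF_\chi)\in\LC(\Omega). \]
If the approximations are close enough, then $\sum_\chi\norm{\widetilde F_\chi}<\veps$. Applying $R_W$ to \eqref{eq:relations} and evaluating at $t$, we obtain
\begin{equation}\label{eq:relations2}
\sum_\chi\chi(\zeta)\widetilde F_\chi(t)=g(\zeta)\qquad(t\in W,\ \zeta\in Z(W)).
\end{equation}

Consider the polynomial $p=\sum_\chi\chi\,p_{\widetilde F_\chi}$. By \eqref{eq:lift} and \eqref{eq:relations2}, $\norm p\le4C\veps$ and $p=g$ on $E$. So $g-p$ is a polynomial vanishing on $E$, and it belongs to $J(E)$. Since $\norm{u-(g-p)}\le(1+4C)\veps$ and $\veps$ was arbitrary, $u\in J(E)$.
\end{proof}

\begin{rem}
The maps $R_W$ are defined only on finite-dimensional spaces, which depend on $u$. We never need to extend them to uniformly bounded operators on $B$. This is how synthesis is obtained without any approximation property.
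\end{rem}

\section{Products which fail synthesis}\label{s:products}

We first need a supply of smooth algebras. Let $X$ be a separable, infinite-dimensional real Banach space. By Markushevich's theorem \cite[Section 1.f]{LT}, there is a biorthogonal system $(e_j,\varphi_j)_{j\in\Nat}$ such that the $e_j$ span a dense subspace of $X$ and the $\varphi_j$ separate its points. Replacing $(e_j,\varphi_j)$ by $(\delta_j^{-1}e_j,\delta_j\varphi_j)$ for small $\delta_j>0$, we may assume that
\begin{equation}\label{eq:scale}
\sum_j\norm{\varphi_j}^2\norm{e_j}\le1.
\end{equation}
Since $\norm{\varphi_j}\norm{e_j}\ge1$, this implies $\sum_j\norm{\varphi_j}\le1$.

Let $\Omega=\Nat\cup\{\infty\}$ be the one-point compactification, and put $\varphi_\infty=0$. Identify $x\in X$ with the continuous function $j\mapsto\varphi_j(x)$ on $\Omega$; then $e_j$ is the indicator function of $\{j\}$. The pointwise product of $x,x'\in X$ is $\sum_j\varphi_j(x)\varphi_j(x')e_j$, which has norm at most $\norm x\norm{x'}$. (This way of making a Banach space into an algebra is folklore.) Hence
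\[ B_1=\Real1\oplus X,\qquad\norm{c1+x}=|c|+\norm x, \]
is a Banach algebra of functions on $\Omega$. For $n\in\Nat$, let $B_n$ be the image in $C(\Omega^n)$ of the $n$-fold projective tensor power of $B_1$, with the quotient norm.

\begin{lem}\label{l:Bn}
$B_n$ is a smooth algebra on $\Omega^n$.
\end{lem}

\begin{proof}
The space $\LC(\Omega)$ is spanned by $1$ and the $e_j$, and $\LC(\Omega^n)$ is its algebraic tensor power. So only condition (ii) needs proof. For $F,F'\in B_n$ put $\norm{F+iF'}'=\norm F+\norm{F'}$; this is subadditive and submultiplicative.

Let $F\in B_n$ with $\norm F\le1/2$. Lift it to a tensor of norm at most $1$, and apply in each place one of the contractive projections of $B_1$ onto $\Real1$ and $X$. This gives $F=\sum_{\sigma\subseteq\{1,\dots,n\}}F_\sigma$, where $F_\sigma$ depends only on the coordinates in $\sigma$, has norm at most $1$, and satisfies $|F_\sigma(j)|\le\prod_{l\in\sigma}\norm{\varphi_{j_l}}$. For $\sigma\ne\emptyset$ and $s\in\Real$,
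\[ e^{isF_\sigma}=1+isF_\sigma+\sum_{j\in\Nat^\sigma}c_j\bigotimes_{l\in\sigma}e_{j_l},\qquad\text{where }|c_j|\le\frac{s^2}2\prod_{l\in\sigma}\norm{\varphi_{j_l}}^2. \]
By \eqref{eq:scale} the series converges absolutely, and $\norm{e^{isF_\sigma}}'\le(1+|s|)^2$. This bound also holds for the constant $F_\emptyset$. Therefore $\norm{e^{isF}}'\le(1+|s|)^q$ with $q=2^{n+1}$.

Put $r=q+2$. Each real $\psi\in C^r(\II)$ has a $2\pi$-periodic $C^r$ extension of comparable norm. Its Fourier coefficients satisfy $|\widehat\psi(m)|\le c\,\norm\psi_{C^r}(1+|m|)^{-r}$, where $c$ depends only on $r$. Taking real parts in $\psi\circ F=\sum_m\widehat\psi(m)e^{imF}$ gives $\norm{\psi\circ F}\le c\,\norm\psi_{C^r}\sum_{m\in\mathbb Z}(1+|m|)^{-2}$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{t:universal}]
By adding a direct summand, we may assume that $X$ is infinite-dimensional. Form $B_1$ from the underlying real space $X_\Real$. By Theorem~\ref{t:construct}, $X_\Real$ is isomorphic to a complemented subspace of $\AR(E)$ for a set of synthesis $E\subseteq\D$. The complexification of $X_\Real$ is isomorphic to $X\oplus\overline X$, so $X$ is isomorphic to a complemented subspace of $\FA(E)$. Now apply Proposition~\ref{p:transfer} to a non-discrete closed abelian subgroup of $G$, and use the remarks after Lemma~\ref{l:quotient}.
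\end{proof}

\begin{proof}[The proof of Theorem~\ref{t:AP}]
If $\FA(E_2)$ has the AP, apply Grothendieck's criterion and Lemma~\ref{l:radical}. If not, then $\cN(X,\FA(E_2))\ne0$ for some separable $X$. Theorem~\ref{t:universal} gives a set of synthesis $E_1\subseteq G_1$ and a left-invertible operator $\alpha:X\to\FA(E_1)$. The map $\alpha\otimes\mathrm{id}$ is then injective on $X\ptp\FA(E_2)$, and it sends $\cN(X,\FA(E_2))$ into $\cN(\FA(E_1),\FA(E_2))$. By Lemma~\ref{l:radical}, $E_1\times E_2$ fails synthesis.
\end{proof}

Together with Enflo's theorem, these two results already answer the product problem. To rule out weak synthesis we use the algebras $B_n$ for $n>1$.

\begin{prop}\label{p:order-n}
For each $n\in\Nat$ there is a set of synthesis $E^{(n)}\subseteq\D$ such that $\cN(\FA(E^{(n)}),\FA(E^{(n)}))$ contains $n$ elements whose product is non-zero.
\end{prop}

\begin{proof}
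By the theorems of Enflo and Grothendieck, $\cN(X_1,X_2)\ne0$ for some separable real spaces $X_1$ and $X_2$. Put $X=X_1\oplus X_2$. Then there are a tensor $z=\sum_ix_i\otimes x_i'\in\cN(X,X)$, with $\sum_i\norm{x_i}\norm{x_i'}<\infty$, and a bounded bilinear form $\beta$ on $X$, such that $\sum_i\beta(x_i,x_i')=1$.

Form $B_1$ and $B_n$ from $X$, and extend $\beta$ to $B_1$ by setting $\beta(1,\cdot)=\beta(\cdot,1)=0$. The formula
\[ \beta_n(F_1\otimes\dots\otimes F_n,\ F_1'\otimes\dots\otimes F_n')=\prod_{l=1}^n\beta(F_l,F_l') \]
defines a bounded bilinear form on the $n$-fold projective tensor power of $B_1$. Suppose that a tensor $F$ vanishes as a function on $\Omega^n$. By Lemma~\ref{l:slice}, $\beta_n(F,\cdot)$ and $\beta_n(\cdot,F)$ vanish on elementary tensors, and hence identically. So $\beta_n$ descends to a bounded bilinear form on $B_n$.

For $x\in X$, let $x^{[l]}\in B_n$ denote $x$ regarded as a function of the $l$th coordinate. Put $z_l=\sum_ix_i^{[l]}\otimes(x_i')^{[l]}\in B_n\ptp B_n$. Each $z_l$ vanishes as a function on $\Omega^n\times\Omega^n$, whereas
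\[ \langle\beta_n,\,z_1\cdots z_n\rangle=\Bigl(\sum_i\beta(x_i,x_i')\Bigr)^n=1. \]

Apply Theorem~\ref{t:construct} to $B_n$, obtaining $E^{(n)}$, $a$ and $b$. The elements $w_l=(a\otimes a)(z_l)$ of $\FA(E^{(n)})\ptp\FA(E^{(n)})$ vanish as functions, so they lie in $\cN(\FA(E^{(n)}),\FA(E^{(n)}))$. Since $a$ is a homomorphism and $ba=\mathrm{id}$, the complexification of the form $\beta_n(b\,\cdot,b\,\cdot)$ takes the value $1$ on $w_1\cdots w_n$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{t:product}]
Let $U_n=\{\omega\in\D:\omega_1=\dots=\omega_n=1\}$, with $U_0=\D$, and let $D_n=U_{n-1}\setminus U_n$. Discarding the first $n$ coordinates identifies $D_n$ with $\D$, and $1_{D_n}\FA(\D)$ with $\FA(\D)$. Using this identification, regard $E^{(n)}$ as a subset of $D_n$. Let $E$ be the compact set $\{e\}\cup\bigcup_nE^{(n)}$, where $e$ is the identity of $\D$.

We claim that $E$ is a set of synthesis. For every $u\in\FA(\D)$ we have $\norm{(u-u(e))1_{U_m}}\to0$ as $m\to\infty$: this is clear for polynomials, and $\norm{1_{U_m}}=1$. So if $u\in I(E)$, then $u=\lim_m\sum_{n\le m}u1_{D_n}$. By synthesis of $E^{(n)}$, each $u1_{D_n}$ is a limit of polynomials which are supported in $D_n$ and vanish on $E^{(n)}$. Hence $u\in J(E)$, proving the claim.

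For $i=1,2$, choose a non-discrete closed abelian subgroup $H_i\le G_i$, and let $E_i\subseteq H_i$ be obtained from $E$ by Proposition~\ref{p:transfer}. If $G_1=G_2$, make the same choices for both. Each $E_i$ is a set of synthesis in $H_i$, hence in $G_i$. Extension by zero from $E^{(n)}$ to $E$, followed by the map from Proposition~\ref{p:transfer}, is a homomorphism $\FA(E^{(n)})\to\FA(E_i)$ with a bounded linear left inverse. Tensoring these maps gives an injective homomorphism
\[ \cN(\FA(E^{(n)}),\FA(E^{(n)}))\to\cN(\FA(E_1),\FA(E_2)). \]
This holds for every $n$, so the algebra on the right is not nilpotent. By Lemma~\ref{l:radical}, $E_1\times E_2$ fails weak synthesis in $H_1\times H_2$. By Lemma~\ref{l:quotient} it also fails weak synthesis in $G_1\times G_2$.
\end{proof}

\section{Masa-bimodules and CSL algebras}\label{s:CSL}

For weak$^*$-closed spaces of operators $\cM_1$ and $\cM_2$, let $\cM_1\wtp\cM_2$ be the weak$^*$-closed span of the elementary tensors. Their \emph{Fubini product} consists of the operators $T$ such that $(\mathrm{id}\otimes\omega)(T)\in\cM_1$ and $(\omega\otimes\mathrm{id})(T)\in\cM_2$ for all normal functionals $\omega$. The space $\cM_1$ has \emph{property $S_\sigma$} if these two products agree for every $\cM_2$.

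A \emph{CSL} is a strongly closed lattice of commuting projections containing $0$ and $I$. We write $\Alg\cL$ for the algebra of operators leaving each member of $\cL$ invariant, and $\cL\otimes\cL$ for the CSL generated by the projections $P\otimes Q$ with $P,Q\in\cL$.

The passage from synthesis to masa-bimodules is due to Arveson \cite{Arv} and Froelich \cite{Fro}; see also \cite{ST}. Its connection with Fubini products is set out in \cite{ET}. For the group $\D$, the part we need can be checked directly.

Using Theorem~\ref{t:product}, fix a set of synthesis $E\subseteq\D$ such that $E\times E$ fails synthesis. Let $\cH=L^2(\D)$, let $\cD$ be the masa of multiplication operators $m_f$, and write $P(U)=m_{1_U}$. The translations $\lambda(x)$ generate another masa, $\VN(\D)$, which is the dual of $\FA(\D)$ under the pairing $\langle\lambda(x),u\rangle=u(x)$. Call a pair $(U,U')$ of clopen sets \emph{admissible} if $UU'\cap E=\emptyset$, and put
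\[ \cM=\{T\in\mathcal B(\cH):P(U)TP(U')=0\text{ for every admissible pair }(U,U')\}. \]
This is a weak$^*$-closed $\cD$-bimodule, invariant under conjugation by each $\lambda(x)$.

\begin{lem}\label{l:bimodule}
$\cM$ is the weak$^*$-closed span of $\{m_f\lambda(x):f\in C(\D),\ x\in E\}$.
\end{lem}

\begin{proof}
These operators clearly lie in $\cM$. Conversely, let $T\in\cM$. For each character $\chi$, form the weak$^*$ integral $T_\chi=\int\chi(x)\lambda(x)T\lambda(x)\,dx\in\cM$. Then $S=m_\chi T_\chi$ commutes with all translations, so $S\in\VN(\D)\cap\cM$.

If $U$ is an open subgroup and $xU\cap E=\emptyset$, then $(xU,U)$ is admissible. Hence $S$ annihilates the function $\langle\lambda(\cdot)1_U,1_{xU}\rangle$, which is a positive multiple of $1_{xU}$. Thus $S$ annihilates $J(E)=I(E)$, and so it lies in the weak$^*$-closed span of $\lambda(E)$. Therefore $T_\chi=m_\chi S$ lies in the stated span.

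Finally, the average of $\lambda(x)T\lambda(x)$ over an open subgroup is a finite sum of operators $T_\chi$, and these averages converge weak$^*$ to $T$ as the subgroup shrinks.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{t:CSL}]
Choose $u=\sum_\chi c_\chi\chi\in I(E\times E)$ and $T\in\VN(\D\times\D)$ such that $T$ annihilates $J(E\times E)$ and $\langle T,u\rangle\ne0$.

Let $(U,U')$ be admissible, and let $\xi,\eta\in L^2(\D\times\D)$ be supported in $U'\times\D$ and $U\times\D$ respectively. The coefficient function $\langle\lambda(\cdot)\xi,\eta\rangle$ is supported in $UU'\times\D$, so it lies in $J(E\times E)$. Hence $(P(U)\otimes I)T(P(U')\otimes I)=0$. The same holds in the second variable, and so $T$ belongs to the Fubini product of $\cM$ with itself.

On the other hand, consider the normal functional $\Psi(R)=\sum_\chi c_\chi\langle R\chi,\chi\rangle$ on $\mathcal B(L^2(\D\times\D))$. It satisfies $\Psi(m_f\lambda(x))=u(x)\int f$ for all $f\in C(\D\times\D)$ and $x\in\D\times\D$. By Lemma~\ref{l:bimodule}, $\Psi$ vanishes on $\cM\wtp\cM$. Taking $f=1$ shows that $\Psi(T)=\langle T,u\rangle\ne0$. Thus $T\notin\cM\wtp\cM$, and $\cM$ does not have property $S_\sigma$.

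Now consider the algebra
\[ \cA=\begin{pmatrix}\cD&\cM\\0&\cD\end{pmatrix}\subseteq\mathcal B(\cH\oplus\cH). \]
It consists exactly of the operators which leave invariant the projections $P(U)\oplus0$ and $I\oplus P(U)$ for all clopen $U$, and $P(U)^\perp\oplus P(U')$ for all admissible $(U,U')$. So $\cA=\Alg\cL$, where $\cL$ is the CSL generated by these commuting projections.

Let $\widetilde T$ be the operator on $(\cH\oplus\cH)\otimes(\cH\oplus\cH)$ whose only non-zero block is $T$, acting from the tensor product of the second summands to that of the first summands. All slices of $\widetilde T$ lie in $\cA$. Hence $\widetilde T$ leaves $P\otimes I$ and $I\otimes Q$ invariant for all $P,Q\in\cL$, and so $\widetilde T\in\Alg(\cL\otimes\cL)$. The corresponding block of any element of $\cA\wtp\cA$ lies in $\cM\wtp\cM$. Therefore $\widetilde T\notin\cA\wtp\cA$.
\end{proof}

\begin{rem}
A closed subset $E$ of a compact metrizable group is a set of synthesis if and only if $\{(x,y):xy^{-1}\in E\}$ is operator synthetic with respect to Haar measure \cite{Fro,ST}. So Theorem~\ref{t:product} also shows that products do not preserve operator synthesis, a question studied in \cite{ET}.
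\end{rem}

\section{Concluding remarks and further questions}

Our sets are built from a Banach space without the AP, and Theorem~\ref{t:AP} shows that any counterexample in abelian groups must produce such a space. It would still be desirable to have examples with a simple geometric description.

\begin{qn}
Is there a compact semi-algebraic set $E\subseteq\Real^d$ for which $\FA(E)$ fails the AP?
\end{qn}

The construction says nothing about the case where the first few powers of a set are well behaved.

\begin{qn}
If $E\subseteq\T$ and $E\times E$ is a set of synthesis, must $E\times E\times E$ be one?
\end{qn}

\appendix
\section{The transfer from $\D$ to other abelian groups}\label{app}

We prove Proposition~\ref{p:transfer}. Nothing here is new: the method is that of Varopoulos \cite{Var}, and synthesis for sums of subsets of a Kronecker set is also treated in work of Drury and Saeki (see \cite{Sae69,Sae75}). Let $V=C(\D)\ptp C(\D)$. Since $C(\D)$ has the AP, $V$ is an algebra of functions on $\D\times\D$.

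\begin{lem}\label{l:V}
Every non-discrete LCA group $G$ contains a compact set of synthesis $S$, homeomorphic to $\D\times\D$ by a map which identifies $\FA(S)$ with $V$.
\end{lem}

\begin{proof}
By \cite[Theorems 2.5.5 and 5.2.2]{Rud}, $G$ contains a Cantor set $P$ which is either a Kronecker set or a set of type $K_q$ in a closed subgroup of exponent $q$. In both cases there is a closed subgroup $Z\ne\{1\}$ of $\T$ such that the characters of $G$ restrict to a uniformly dense subset of $C(P,Z)$. Split $P$ into two Cantor sets $P_1$ and $P_2$, and put $S=P_1P_2$. The density property shows that multiplication $P_1\times P_2\to S$ is injective, so we may regard $V$ as an algebra of functions on $S$.

Let $Q=\FA(G)/J(S)$. Characters restrict to elementary tensors of norm $1$, so restriction gives a contractive homomorphism $\rho:Q\to V$. It suffices to show that $\rho$ is bijective.

A function $u$ which agrees near $S$ with an element of $\FA(G)$ has a class $[u]\in Q$, depending only on its germ at $S$. Fix $v\in\FA(G)$ equal to $1$ near $S$, and put $c=\norm v$. Then $\norm{[\phi\circ\chi]}\le c\norm\phi$ for all $\phi\in\FA(\T)$ and $\chi\in\widehat G$. Each locally constant function $f$ on $S$ extends to a locally constant function near $S$, and so defines an element $\iota(f)\in Q$. The map $\iota$ is a homomorphism and $\rho\iota=\mathrm{id}$.

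Fix $z\in Z\setminus\{1\}$, and $\phi\in\FA(\T)$ equal to $1$ near $z$ and to $0$ near $1$. Given a clopen set $U\subseteq P_1$, choose a character $\chi$ close to $z$ on $U$ and close to $1$ on $P\setminus U$. Then $\iota(1_U\otimes1)=[\phi\circ\chi]$, which has norm at most $c\norm\phi$. A locally constant function with values in $[0,1]$ is a convex combination of indicator functions of clopen sets. So $f\mapsto\iota(f\otimes1)$ is bounded for the uniform norm, and likewise in the second variable. Hence $\iota$ extends to a bounded homomorphism $V\to Q$ with $\rho\iota=\mathrm{id}$. Its range $Q_0$ is a closed subalgebra, and it remains to show that $Q_0=Q$.

Let $\Lambda\subseteq\T$ be finite and let $\veps>0$. Since $\Lambda$ is a set of synthesis, the identity function on $\T$ is within $\veps$, in $\FA(\T)$, of a function which is constant near each point of $\Lambda$. So there is $\delta(\Lambda)>0$ such that $\operatorname{dist}([\chi],Q_0)\le c\veps$ whenever $\chi(S)$ lies within $\delta(\Lambda)$ of $\Lambda$.

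Now let $\chi$ be any character. Choose a locally constant $f:P\to Z$ with $|\chi-f|<\delta(\{1\})/4$ on $P$, and put $\Lambda=f(P_1)f(P_2)$. Choose a character $\chi'$ with $|\chi'-f|<\min(\delta(\{1\}),\delta(\Lambda))/4$ on $P$. Then both $[\chi']$ and $[\chi\overline{\chi'}]$ are within $c\veps$ of $Q_0$, so their product $[\chi]$ is within $c^2(2\veps+\veps^2)$ of $Q_0$. Thus $[\chi]\in Q_0$ for all $\chi$. Every element of $Q$ is a Bochner integral $\int k(\chi)[v\chi]\,d\chi$ with $k\in L^1(\widehat G)$, and so $Q_0=Q$.
\end{proof}

\begin{proof}[The proof of Proposition~\ref{p:transfer}]
Let $E^*=\{(x,y)\in\D\times\D:xy\in E\}$. Define $\Gamma:\FA(\D)\to V$ and $\Pi:V\to\FA(\D)$ by
\[ (\Gamma u)(x,y)=u(xy),\qquad(\Pi w)(x)=\int_\D w(xz,z)\,dz. \]
Both are contractions, since $\Gamma\chi=\chi\otimes\chi$ and $\Pi(f\otimes f')=f*f'$. Moreover $\Pi\Gamma=\mathrm{id}$, and
\[ \Gamma(I(E))\subseteq I_V(E^*),\qquad\Gamma(J(E))\subseteq J_V(E^*),\qquad\Pi(I_V(E^*))\subseteq I(E). \]
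So $\Gamma$ induces a homomorphism $\FA(E)\to V/I_V(E^*)$, with a left inverse induced by $\Pi$.

Let $w\in I_V(E^*)$, and for $\chi\in\widehat\D$ put $w_\chi(x,y)=\int w(xz,yz)\chi(z)\,dz$. A change of variable gives $w_\chi=(1\otimes\chi)\,\Gamma\Pi((1\otimes\chi)w)$. Since $I(E)=J(E)$, it follows that $w_\chi\in J_V(E^*)$. The average of $w(xz,yz)$ over $z$ in an open subgroup is a finite sum of functions $w_\chi$, and these averages converge to $w$ in $V$. Hence $I_V(E^*)=J_V(E^*)$.

Finally, let $E'\subseteq S$ correspond to $E^*$ under the homeomorphism of Lemma~\ref{l:V}. Then $\FA(E')\cong V/I_V(E^*)$, and $E'$ is a set of synthesis in $G$ by Lemma~\ref{l:quotient}.
\end{proof}

\end{document}
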